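\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Homeo}{{\rm Homeo}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wt}{\widetilde}

\title{On realising the mapping class groups of highly connected manifolds by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

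\begin{document}
\maketitle

\begin{abstract}
For a closed smooth $(k-1)$-connected $2k$-manifold $M$ with middle Betti number $b$ and $2k \geq 3(b+3)^2$, we show that a finite index subgroup of the mapping class group $\pi_0\Homeo(M)$ lifts to $\Homeo(M)$. In particular, if $k$ is large compared with $r$, then a finite index subgroup of $Sp(2r,\Z)$ or $O(r,r;\Z)$ acts on $\#_r(S^k \times S^k)$ by homeomorphisms, inducing the standard action on homology. The actions are smooth away from one point.
\end{abstract}

\section{Introduction}

Fix $k \geq 3$ and a closed oriented smooth $2k$-manifold $M$ which is $(k-1)$-connected. We write $H := H_k(M;\Z)$, $b$ for the rank of $H$ and $\phi$ for the intersection form. With all homeomorphisms understood to preserve the orientation, there are homomorphisms
\begin{equation} \label{maineqn}
\Homeo(M) \longrightarrow \pi_0\Homeo(M) \longrightarrow \Aut(\phi).
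\end{equation}
The basic example is
\[ M_r^{2k} := \#_r(S^k \times S^k), \]
for which $b = 2r$ and $\Aut(\phi)$ is $Sp(2r,\Z)$ or $O(r,r;\Z)$ as $k$ is odd or even.

Much is known about the second homomorphism of (\ref{maineqn}) and its smooth and homotopy theoretic analogues \cite{Kre, Ba, Cr, GRW, Kra}. Our subject is the first. The Nielsen realisation problem asks which subgroups of a mapping class group lift to groups of homeomorphisms or diffeomorphisms; see \cite{MT} for a survey.

For large subgroups the known answers are mostly negative. Morita \cite{Mo} proved that for a surface of large genus no subgroup of finite index lifts to diffeomorphisms. Markovic and \v{S}ari\'c \cite{Ma, MS} proved that in genus at least two the whole group does not lift to homeomorphisms. For $k = 3, 7$ and $r > 1$, Crowley \cite[Corollary 1.4]{Cr} showed that the standard action of $Sp(2r,\Z)$ on $H$ is not induced by any action on $M_r^{2k}$, even one up to homotopy. For $k \equiv 5$ mod $8$ and $r \geq 5$, a theorem of Krannich and Randal-Williams \cite{KRW} rules out smooth actions of all finite index subgroups as well (Remark \ref{smoothrem}). Our main result goes in the opposite direction.

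\begin{Theorem} \label{mainthm}
If $2k \geq 3(b+3)^2$, then $\Homeo(M) \to \pi_0\Homeo(M)$ splits over a subgroup $\Gamma$ of finite index. The splitting can be chosen so that $\Gamma$ fixes a point $* \in M$ and acts smoothly and freely on $M - *$.
\end{Theorem}

\begin{Corollary} \label{actcor}
Let $2k \geq 3(2r+3)^2$. A finite index subgroup of $Sp(2r,\Z)$, for $k$ odd, or of $O(r,r;\Z)$, for $k$ even, acts on $M_r^{2k}$ by homeomorphisms so that the induced action on $H$ is the standard one.
\end{Corollary}

The bound on $k$ comes only from the dimension of the group which is to act. Let $\Aut(\alpha) \subset \Aut(\phi)$ be the automorphism group of Wall's extended quadratic form, recalled in Subsection \ref{Wallsubsec}. With no restriction on $b$ we have

\begin{Theorem} \label{genthm}
Let $\Gamma$ be a group with a finite classifying space of dimension at most $d$, where $d \geq 2$, and let $\rho : \Gamma \to \Aut(\alpha)$ be a homomorphism. If $k \geq 6d+9$, then a finite index subgroup of $\Gamma$ acts on $M$ by homeomorphisms inducing $\rho$ on $H$. The action fixes a point and is smooth and free on its complement.
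\end{Theorem}

\begin{Remark} \label{smoothrem}
In general the non-smooth point cannot be removed. If $k \equiv 5$ mod $8$ and $r \geq 5$, then $\pi_0{\rm Diff}(M_r^{2k})$ is not residually finite \cite{KRW}, while the kernel of its action on $H$ is finite \cite{Kre}. A smooth action as in Corollary \ref{actcor} would give it a linear subgroup of finite index, which is impossible. So for these $k$ and $r$, with $k$ large, the smooth and topological problems have opposite answers.
\end{Remark}

\begin{Remark}
By the Mather--Thurston theorem \cite{T}, every topological $M$-bundle over a closed manifold is cobordant to a flat one, and Freedman \cite{Fr} has given control over the cobordism. These results change the base, and with it the group which acts. We know of no earlier action as in Corollary \ref{actcor} of a finite index subgroup of $Sp(2r,\Z)$ with $r \geq 2$. We do not claim that our bounds are sharp, although the $C^0$ form of Zimmer's conjecture predicts that $k$ must grow with $r$; see \cite{Fi}.
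\end{Remark}

The main difficulty is the intersection form. If an infinite group acts properly on a manifold, then each cycle is disjoint from almost all translates of any other, so the action on $M - *$ cannot be proper. We start from a proper action on an open manifold $V$ with the right homotopy type but with zero intersection form. We then create the intersections by plumbing $V$ to itself along a non-compact invariant submanifold. This destroys properness but yields a Hausdorff manifold, and the unwanted homotopy which it introduces is low-dimensional and can be killed by handles.

We proceed as follows. Subsection \ref{Wallsubsec} recalls the results from the literature which we use. Section \ref{algsec} is homotopy theoretic: Proposition \ref{familyprop} shows that a finite index subgroup of $\Aut(\alpha)$ acts coherently on a wedge of spheres with a quadratic form. Section \ref{topsec} is geometric: Proposition \ref{realprop} turns such data into an action on $M - *$. In Section \ref{mcgsec} we use Crowley's global derivative to realise the homologically trivial mapping classes, and we prove the theorems.

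\subsection{Theorems of Wall and Baues} \label{Wallsubsec}

From now on $k > 8$. In a simply connected oriented smooth $2k$-manifold every $x \in \pi_k$ is represented by an embedded sphere, whose normal bundle $\alpha(x) \in \pi_{k-1}(SO_k)$ depends only on $x$. Let $\tau \in \pi_{k-1}(SO_k)$ be the tangent bundle of $S^k$. It generates the kernel of the stabilisation $S : \pi_{k-1}(SO_k) \to \pi_{k-1}(SO)$. It has Euler number $2$ if $k$ is even and order $2$ if $k$ is odd. By \cite{Wa1}, the Euler number of $\alpha(x)$ is $\phi(x,x)$ and
\[ \alpha(x+y) = \alpha(x) + \alpha(y) + \phi(x,y)\tau. \]
If $k$ is odd and $x$ is represented by an immersion with normal bundle $\nu$ and $\mu$ transverse double points, then
\begin{equation} \label{immeqn}
\alpha(x) = \nu + \mu\tau.
\end{equation}
We write $\Aut(\alpha)$ for the group of automorphisms of $H$ which preserve $\phi$ and $\alpha$.

\begin{Theorem}[{\cite{BLL, Si, Wa1}}] \label{classthm}
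Let $U$ be an oriented open smooth $2k$-manifold which is homotopy equivalent to a finite wedge of $k$-spheres and simply connected at infinity. Every isomorphism $H_k(U) \cong H$ preserving $\phi$ and $\alpha$ is induced by a diffeomorphism $U \cong M - *$.
\end{Theorem}

Indeed, by \cite{BLL, Si} $U$ is the interior of a compact manifold with simply connected boundary. This is a handlebody with only $k$-handles, and Wall's classification applies.

\begin{Theorem}[{\cite{Wa2}}] \label{embthm}
Let $f$ be a $(2h-s+1)$-connected map from a finite complex of dimension $h \leq s-3$ to a smooth $s$-manifold. Then $f$ is homotopic to a homotopy equivalence onto a compact codimension zero submanifold.
\end{Theorem}

We also use the theorem of Barratt and Mahowald \cite{BM} that $\pi_q(SO_j) \to \pi_q(SO)$ is onto if $j \geq 13$ and $q < 2(j-1)$.

Finally, let $\mathcal{T}(M)$ be the kernel of $\pi_0\Homeo(M) \to \Aut(\phi)$. By \cite[Theorem 1.4]{Ba} only finitely many homotopy classes of oriented self-equivalences of $M$ act trivially on $H$. So the mapping classes homotopic to the identity have finite index in $\mathcal{T}(M)$. By the topological pseudo-isotopy theorem \cite{BLR} they form a quotient of the structure group of $M \times [0,1]$ relative to its boundary. The surgery exact sequence \cite{KS} identifies this group with $\Hom(H, L_{k+1}(\Z))$. Hence we have

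\begin{Lemma} \label{torellilem}
If $k \not\equiv 3$ mod $4$, then $\mathcal{T}(M)$ is finite. If $k \equiv 3$ mod $4$, it has a finite index subgroup which is a quotient of $\Z^b$.
\end{Lemma}

\section{Quadratic forms, Moore spaces and subgroups of finite index} \label{algsec}

In this section and the next we fix $d \geq 2$, assume that $k \geq 6d+9$, and put
\[ m := 2d+2, \quad s := k+m, \quad j := k-m, \quad N := d+2, \quad \ell := 2k+N+1. \]
Thus $k \geq 3m+3$ and $j \geq 2m+3 \geq 15$. Let $K := \vee_b S^k$, with $H_k(K)$ identified with $H$.

\begin{Lemma} \label{betalem}
There are a homomorphism $\eta : H \to \pi_{k-1}(SO_j)$ and a bilinear form $\beta : H \times H \to \Z$ such that, after stabilising $\eta(x)$ to $SO_k$,
\[ \phi(x,y) = \beta(x,y) + (-1)^k\beta(y,x), \qquad \alpha(x) = \eta(x) + \beta(x,x)\tau. \]
\end{Lemma}

\begin{proof}
The map $S\alpha$ is additive, and by \cite{BM} it lifts to a homomorphism $\eta$. Then $\alpha(x) - \eta(x) = q(x)\tau$, where $q$ is a quadratic refinement of $\phi$ with values in $\Z$ or $\Z/2$ as $k$ is even or odd. In the even case Euler numbers give $\phi(x,x) = 2q(x)$. In a basis of $H$, let $\beta$ be upper triangular, equal to $\phi$ above the diagonal, and given by integer lifts of the values of $q$ on the diagonal.
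\end{proof}

We fix $\eta$ and $\beta$, and regard $\eta$ as an oriented rank $j$ bundle over $K$. We encode $\beta$ by an equivariant map, as is usual for double points in the metastable range; cf.\ \cite{HQ}. Let $S^{\ell\sigma}$ be the one-point compactification of $\R^\ell$ with the involution $-1$. For a finite based complex $A$ put
\[ \cQ(A) := \Map_*^{\Z/2}(A \wedge A \wedge S^N_+, \, \Omega S^{\ell\sigma}), \]
where $\Z/2$ exchanges the copies of $A$ and acts antipodally on $S^N$.

An element $\psi \in \cQ(K)$ has two homotopy invariants. For $x, y : S^k \to K$, composition with $x \wedge y$ gives a map $S^k \times S^k \times S^N \times [0,1] \to S^{\ell\sigma}$ which sends the boundary to $\infty$. Its degree $\phi_\psi(x,y)$ is bilinear in $x$ and $y$. For $x = y$ the map is equivariant. After making it equivariantly transverse to $0$, we let $q_\psi(x) \in \Z/2$ be the number of orbits of zeros.

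Choose an open disc $\Delta \subset S^N$ disjoint from $-\Delta$. The suspension of $K \wedge K \wedge \Delta^+$ is a wedge of $\ell$-spheres indexed by pairs of basis vectors of $H$, and we map it to $S^{\ell\sigma}$ with degrees given by $\beta$. Extending equivariantly over $-\Delta$, and by the base point elsewhere, defines $\psi_\beta \in \cQ(K)$. The involutions of the source and target have degrees $(-1)^{k+N+1}$ and $(-1)^{N+1}$, so
\begin{equation} \label{psieqn}
\phi_{\psi_\beta} = \phi \qquad \text{and} \qquad q_{\psi_\beta}(x) = \beta(x,x) \text{ mod } 2.
\end{equation}

\begin{Definition} \label{familydef}
A {\em quadratic family} over a connected based complex $B$ consists of
\begin{enumerate}
\item[(i)] a fibration $E \to B$ with a section $z$ and with fibre $K$ over the base point;
\item[(ii)] a $\Z/2$-map $\Psi : E \times_B E \times S^N \to \Omega S^{\ell\sigma}$ whose restriction to this fibre is equivariantly homotopic to $\psi_\beta$;
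\item[(iii)] an oriented rank $j$ bundle $\xi$ over $E$ with $z^*\xi$ trivial and $\xi|_K \cong \eta$.
\end{enumerate}
Its {\em monodromy} is the action of $\pi_1(B)$ on $H = H_k(K)$.
\end{Definition}

\begin{Proposition} \label{familyprop}
There is a finite index subgroup $G_0 \subset \Aut(\alpha)$ with the following property. If $B$ is a connected complex of dimension at most $d$, then every homomorphism $\pi_1(B) \to G_0$ is the monodromy of a quadratic family.
\end{Proposition}

The obstructions to building a family have finite coefficients. This alone does not make them vanish on a subgroup of finite index, as Remark \ref{smoothrem} illustrates. We show that they can be killed by level structures, adapting Sullivan's use of profinite completion \cite{Su}.

Let $F$ be the homotopy fibre of the map
\[ BSO_j \longrightarrow \prod_{k < 4i \leq k+d+2} K(\Z,4i) \]
given by the Pontrjagin classes. Since $j < k$ and $k+d+2 < 2j-2$, the groups $\pi_{k+i}(F)$ are finite for $1 \leq i \leq d+1$. Moreover $\pi_k(F) \to \pi_k(BSO_j)$ is onto and $\pi_k(F) \to \pi_k(BSO)$ has finite kernel. We choose a lift $\hat\eta : K \to F$ of $\eta$ and put
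\[ \cF(A) := \cQ(A) \times \Map_*(A,F), \qquad \omega := (\psi_\beta, \hat\eta) \in \cF(K). \]

Let $A_n := \vee_b (S^{k-1} \cup_n e^k)$ and let $\theta_n : A_n \to K$ collapse the $(k-1)$-skeleton. If $n$ divides $n'$, there is a map $A_n \to A_{n'}$ over $K$ of degree $n'/n$ on the $(k-1)$-spheres. We let $n$ run through the factorials. A tower of groups is {\em pro-trivial} if each term receives the trivial homomorphism from some later term. Subtowers, quotients and extensions of pro-trivial towers are pro-trivial.

\begin{Lemma} \label{prolem}
Let $\cX$ be $\cF$ or $\Map_*(-,K)$, and take any base point in $\cX(K)$.
\begin{enumerate}
\item[{\em (i)}] $\pi_i\cX(A_n)$ is finite for $0 \leq i \leq d+1$.
\item[{\em (ii)}] For $1 \leq i \leq d+1$, the kernels and the cokernels of $\theta_n^* : \pi_i\cX(K) \to \pi_i\cX(A_n)$ form pro-trivial towers.
\item[{\em (iii)}] The $\Aut(\alpha)$-orbit of $[\omega] \in \pi_0\cF(K)$ is finite.
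\end{enumerate}
\end{Lemma}

\begin{proof}
All our spaces and maps are loop spaces and loop maps, so the base point is immaterial. For $X$ simply connected and of finite type there are exact sequences
\[ 0 \to \Hom(H,\pi_{k+i}X)/n \to \pi_i\Map_*(A_n,X) \to \Hom(H,\pi_{k+i-1}X)[n] \to 0, \]
where $[n]$ denotes $n$-torsion. The bonding maps on the right are multiplication by $n'/n$, so that tower is pro-trivial. Hence the middle groups are finite and their limit is the profinite completion of $\pi_i\Map_*(K,X)$.

The same conclusion holds for $\cQ$. Indeed, $\cQ(A)$ is a space of sections over $\R P^N$. For $A = K$ or $A_n$, its homotopy groups in our range are those of the corresponding spectrum of stable sections. The cells of $\R P^N$ give this spectrum a finite filtration whose quotients are shifts of the dual of $A \wedge A$. The stable version of the exact sequence above, applied to each smash factor in turn, shows that the stable cohomotopy groups of $A_n \wedge A_n$ are finite, with limit the completion of those of $K \wedge K$. We conclude by the five lemma, since completion is exact on finitely generated abelian groups and limits are exact on finite groups. This proves (i).

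In our range $\pi_i\cQ(K)$ is finitely generated, and rationally it is an eigenspace of the involution on $\wt H^{2k+N-i}(K \wedge K \wedge S^N_+;\Q)$. It is therefore finite for $0 < i < N$, and $\psi \mapsto \phi_\psi$ has finite kernel on $\pi_0\cQ(K)$. The groups $\pi_{k+i}(K)$ and $\pi_{k+i}(F)$ are also finite for $1 \leq i \leq d+1$. So for these $i$ we have $\pi_i\cX(K) \cong \lim \pi_i\cX(A_n)$. A tower of finite groups with trivial limit is pro-trivial, which gives (ii).

For (iii), the $\Aut(H)$-equivariant map
\[ \pi_0\cF(K) \longrightarrow \Hom(H \otimes H,\Z) \oplus \Hom(H,\pi_k(BSO)) \]
is finite-to-one. It sends $[\omega]$ to $(\phi,S\alpha)$, which is fixed by $\Aut(\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{familyprop}]
Let $\cG$ be the monoid of based self-equivalences of $K$, so that $\pi_0\cG = \Aut(H)$. We view $B\cG$ as the moduli space of based spaces $K' \simeq K$. Consider the following moduli spaces over $B\cG$:
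\begin{itemize}
\item $\cM$, of pairs $(K',\omega')$ with $\omega' \in \cF(K')$;
\item $\cN_n$, of pairs $(K',\theta)$ with $\theta : A_n \to K'$ a based map;
\item $\cM_n$, of triples $(K',\theta,\omega')$ together with a path in $\cF(A_n)$ from $\theta^*\omega'$ to $\theta_n^*\omega$.
\end{itemize}
Thus $\cM$ and $\cN_n$ are the homotopy orbit spaces of $\cG$ acting on $\cF(K)$ and $\Map_*(A_n,K)$, and $\cM_n$ is a homotopy fibre of the evaluation map $\cM \times_{B\cG} \cN_n \to \cF(A_n)$. They are based by $K$, $\theta_n$ and $\omega$. Restriction along $A_n \to A_{n'}$ makes $\{\cN_n\}$ and $\{\cM_n\}$ into towers. A based map $B \to \cM$ determines a quadratic family over $B$.

There are fibrations
\[ \Map_*(A_n,K) \to \cN_n \to B\cG \qquad \text{and} \qquad \Phi_n \to \cM_n \to \cN_n, \]
where $\Phi_n$ is the homotopy fibre of $\theta_n^* : \cF(K) \to \cF(A_n)$. The boundary map $\pi_i\cG \to \pi_i\Map_*(A_n,K)$ of the first is $\theta_n^*$. By Lemma \ref{prolem} (ii), the towers $\pi_i\cN_n$ for $2 \leq i \leq d$, $\ker(\pi_1\cN_n \to \Aut(H))$, and $\pi_i\Phi_n$ for $1 \leq i \leq d$ are all pro-trivial. Hence so are
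\[ \pi_i\cM_n \quad (2 \leq i \leq d) \qquad \text{and} \qquad \ker(\pi_1\cM_n \to \Aut(H)). \]
We may therefore choose levels $n_1 \geq n_2 \geq \dots \geq n_d$ so that $\cM_{n_1} \to \cM_{n_2}$ kills this kernel and $\cM_{n_i} \to \cM_{n_{i+1}}$ kills $\pi_i$ for $2 \leq i < d$.

Let $G_0$ be the intersection of $\Aut(\alpha)$ with the image of $\pi_1\cM_{n_1}$. This image is the stabiliser of the base component of the fibre of $\cM_{n_1} \to B\cG$. By Lemma \ref{prolem} (i), the set of components of that fibre maps to $\pi_0\cF(K)$ in a finite-to-one manner. So $G_0$ has finite index in $\Aut(\alpha)$ by Lemma \ref{prolem} (iii).

By the choice of $n_1$, the inclusion $G_0 \subset \Aut(H)$ lifts to a homomorphism $G_0 \to \pi_1\cM_{n_2}$. A homomorphism $\pi_1(B) \to G_0$ is thus induced by a map $B^{(2)} \to \cM_{n_2}$. Inductively, a map $B^{(i)} \to \cM_{n_i}$ extends over $B^{(i+1)}$ once it is composed with $\cM_{n_i} \to \cM_{n_{i+1}}$. We arrive at the required map $B \to \cM_{n_d} \to \cM$.
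\end{proof}

\section{Plumbing and actions on $M - *$} \label{topsec}

Manifolds in this section are smooth, Hausdorff and second countable. If $\Gamma$ acts smoothly on $U$, we write $U_{h\Gamma}$ for the Borel construction. The {\em tangent bundle} of $U_{h\Gamma}$ is the bundle induced by $TU$.

\begin{Proposition} \label{realprop}
Let $B$ be a finite aspherical complex of dimension at most $d$, let $\Gamma = \pi_1(B)$, and let $(E,\Psi,\xi)$ be a quadratic family over $B$. Then $\Gamma$ acts smoothly and freely on $M - *$, preserving the orientation and inducing the monodromy on $H$. Moreover, there is a homotopy equivalence $E \simeq (M-*)_{h\Gamma}$ over $B$ under which the tangent bundle is stably $\xi$.
\end{Proposition}

As our actions are not proper, we need some control at infinity. Put $c := 2m+2$, so that $c < j$.

\begin{Definition}
A manifold $U$ has {\em property} (P) if every compact $C \subset U$ lies in a compact set $C'$ such that every map $(P,P_0) \to (U,U-C')$ from a compact polyhedral pair of dimension at most $c$ is homotopic rel $P_0$ to a map into $U - C$.
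\end{Definition}

A simply connected open manifold with property (P) is simply connected at infinity.

\begin{Lemma} \label{gluelem}
Let $U_0$ be an open subset of a manifold $U$. Let $W \to X$ be a vector bundle of rank greater than $c$ over a manifold, and let $X_0 \subset X$ be closed. Suppose that $g : W \to U$ is a local diffeomorphism with $g^{-1}(U-U_0) = W|X_0$ which maps $W|X_0$ bijectively onto $U - U_0$.
\begin{enumerate}
\item[{\em (i)}] $U$ is the homotopy pushout of $U_0 \leftarrow W|(X-X_0) \to W$.
\item[{\em (ii)}] If $U_0$ has property {\em (P)}, then so does $U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The inverse of $g$ on $U - U_0$ is a continuous section of a local homeomorphism over a closed subset of a paracompact space, so it extends to a neighbourhood. Thus $g$ embeds an open neighbourhood $O$ of $W|X_0$. The open covers $U = U_0 \cup g(O)$ and $W = W|(X-X_0) \cup O$ have intersections which are identified by $g$, and (i) follows.

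For (ii), write $W_a(X')$ for the closed disc bundle of radius $a$ over $X' \subset X$. A compact set $C \subset U$ lies in $C_0 \cup g(W_a(X_1))$ for some $a$ and some compact sets $C_0 \subset U_0$ and $X_1 \subset X$. Let $X_2$ be a compact neighbourhood of $X_1$. Choose a relatively open neighbourhood $X_3$ of $X_0 \cap X_2$ in $X_2$ so small that each point of
\[ Q := g(W_{2a}(\overline{X}_3)) \]
lies outside $C_0$ and has only one preimage in $W_{2a}(X_2)$. This is possible by compactness, since $g$ is locally injective and points of $U - U_0$ have only one preimage. The set
\[ C_1 := C_0 \cup g(W_{2a}(X_2 - X_3)) \]
is a compact subset of $U_0$. Let $C_1'$ be given by (P) for $C_1 \subset U_0$, and put $C' := C_1' \cup g(W_{2a}(X_2))$.

Let $f : (P,P_0) \to (U,U-C')$ be given. Choose a subpolyhedron of $P$ which maps into $U_0$ and contains $f^{-1}(C_1')$ in its interior. Applying (P) to it, relative to its frontier and to $P_0$, we make $f$ miss $C_1$. By general position we also make $f$ miss the image of the zero section over $X_2$.

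Choose $\chi : X \to [0,1]$ with $\chi = 1$ on $X_1$ and with support in the interior of $X_2$. On $f^{-1}(Q)$, push $f$ radially in the fibres of $W$, so that a vector $v$ over $x$ acquires length $(1-\chi(x))|v| + 2a\chi(x)$. Since $f$ misses $C_1$, only points mapping to the interior of $Q$ move, so this is a homotopy of $f$ rel $P_0$. By the choice of $X_3$ the resulting map misses both $C_0$ and $g(W_a(X_1))$.
\end{proof}

The next lemma attaches orbits of low-dimensional handles at infinity. Their attaching regions are allowed to overlap and need not be locally finite.

\begin{Lemma} \label{handlelem}
Let a countable group $\Gamma$ act smoothly and freely on a $2k$-manifold $U$ with property {\em (P)}. Let $Z$ be obtained from $U_{h\Gamma}$ by attaching countably many $i$-cells, where $1 \leq i \leq c$. Suppose that the map to $B\Gamma$ and the stable tangent bundle are extended over $Z$. Then $U$ is an invariant open subset of a manifold $U^+$ with property {\em (P)} and a smooth free action, such that $U^+_{h\Gamma} \simeq Z$ relative to $U_{h\Gamma}$, compatibly with both extensions.
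\end{Lemma}

\begin{proof}
The extensions give, for each cell $\lambda$, a map $S^{i-1} \to U$ and a stable trivialisation of $TU$ along it. By (P) this map is homotopic to maps lying outside larger and larger compact sets. By (P) again, the homotopies between consecutive maps can be chosen to leave every compact set. So it extends to a proper map $a_\lambda : S^{i-1} \times [0,\infty) \to U$.

Now $2i < 2k$, the action is free, and there are only countably many pairs $(\gamma,\lambda)$. By multijet transversality and Baire's theorem we may thus assume that the maps $\gamma a_\lambda$ are proper embeddings with pairwise disjoint images. Thicken $a_\lambda$ to a proper embedding
\[ t_\lambda : S^{i-1} \times [0,\infty) \times D^{2k-i} \longrightarrow U. \]
Identify $S^{i-1} \times (0,\infty)$ with $\R^i - 0$ by $(u,t) \mapsto u/t$. As $2k-i > i$, we can choose the normal framing so that the framing of $\R^i \times D^{2k-i}$ induces the given stable trivialisation.

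We may choose the $t_\lambda$ so thin that any two distinct tubes $\gamma t_\lambda$ and $\gamma' t_{\lambda'}$ are disjoint once both are restricted to $[T,\infty)$, for some $T$ depending on the pair. To see this, enumerate the $\Gamma$-orbits of pairs and choose disjoint neighbourhoods of the two closed cores in the $n$-th pair. Require the two tubes to lie in these neighbourhoods over $[n,\infty)$. This imposes only finitely many conditions over each bounded interval.

Form $U^+$ by gluing to $U$, for each $(\gamma,\lambda)$, a copy of $\R^i \times {\rm int}\,D^{2k-i}$ along $(\R^i - 0) \times {\rm int}\,D^{2k-i}$ by means of $\gamma t_\lambda$. The new points are those of the cocores $0 \times {\rm int}\,D^{2k-i}$. They are separated from the points of $U$ because the $t_\lambda$ are proper. Points on different cocores are separated from each other by the choice of the tubes. So $U^+$ is a manifold, on which $\Gamma$ acts smoothly and freely. Lemma \ref{gluelem}, with $X$ a disjoint union of copies of $\R^i$, gives property (P) and the homotopy type. The choice of framings gives the tangent bundle.
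\end{proof}

\begin{proof}[Proof of Proposition \ref{realprop}]
We use a tilde for covering spaces with group $\Gamma$.

\medskip
\noindent
{\em Step 1: a proper action.} Let $Y_B \subset \R^s$ be an open regular neighbourhood of a polyhedron homotopy equivalent to $B$. The space $E$ has the homotopy type of a finite complex of dimension at most $k+d \leq s-3$. The map $E \to B \simeq Y_B$ is $k$-connected and $2(k+d)-s+1 = k-1$. By Theorem \ref{embthm} there is an open subset $Y \subset Y_B$ with $Y \simeq E$ over $B$.

Thus $Y$ is framed, $\wt Y \simeq K$, and $\wt Y$ is an open subset of the contractible manifold $\wt Y_B$. We give $Y$ a complete metric and regard $\xi$ as a smooth Euclidean bundle over $Y$. Let $V$ be the total space of its pullback to $\wt Y$. This is a $2k$-manifold on which $\Gamma$ acts freely and properly.

\medskip
\noindent
{\em Step 2: the double point manifold.} The inclusion of $\wt E \times_{\wt B} \wt E \times S^N$ in $\wt E \times \wt E \times S^N$ is a homotopy equivalence, and it is equivariant for the free actions of $\Gamma \times \Z/2$, where $\Gamma$ acts diagonally. So $\Psi$ gives a $\Gamma$-invariant, $\Z/2$-equivariant map
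\[ \Psi : \wt Y \times \wt Y \times S^N \times [0,1] \longrightarrow S^{\ell\sigma} \]
which sends the boundary to $\infty$. Forgetting $\Gamma$, it is equivariantly homotopic to $\psi_\beta$. Working on the quotient manifold we make $\Psi$ transverse to $0$, and we put $\cD := \Psi^{-1}(0)$.

This is a manifold of dimension $2s-2k = 2m$ with a free proper action of $\Gamma \times \Z/2$. Write $\iota$ for the involution and $e_0 : \cD \to \wt Y$ for the first projection. Since $S^N \times [0,1]$ is compact, the map $(e_0,e_0\iota) : \cD \to \wt Y \times \wt Y$ is proper.

Put $D := \cD/\Gamma$ and $\bar D := D/\iota$, and let $L \to \bar D$ be the line bundle of this double cover. Transversality and the framing of $Y$ give
\[ T\bar D \oplus \ell L \cong s(\R \oplus L) \oplus (N+1)L. \]
As $\ell - s - N - 1 = j$, we obtain a stable framing of
\begin{equation} \label{frameeqn}
T\bar D \oplus j(\R \oplus L).
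\end{equation}
It pulls back to a stable framing of $D$. Up to a sign depending only on the dimensions, this orients $\cD$ as the zero set of $\Psi$.

\medskip
\noindent
{\em Step 3: embedding it.} The map $D \to Y$ induced by $e_0$ is not proper, so general position alone does not make it an embedding. Triangulate $Y$ with simplices of intrinsic diameter at most $1$, and let $\Lambda$ be the $2m$-skeleton. After a small perturbation our map misses the dual $(s-2m-1)$-skeleton, and we push it into $\Lambda$ within simplices.

Since $4m < s$, we can next perturb it off $\Lambda$ by an amount which tends to zero at infinity in $D$. The result is a {\em proper} map $D \to Y - \Lambda$, which we approximate by a proper embedding. Lifting these homotopies gives an equivariant embedding $e : \cD \to \wt Y$. Points have moved a bounded distance, so $(e,e\iota)$ is proper, and it is properly and equivariantly homotopic to $(e_0,e_0\iota)$.

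The normal bundle of $D$ in $Y$ has rank $j > 2m+1$. So it has a framing which, together with the framing of $Y$, induces the stable framing of $D$ from Step 2. We obtain an equivariant open embedding
\[ t : \cD \times \R^j \longrightarrow \wt Y, \]
which we choose so that $t(x,u)$ is always within distance $1$ of $e(x)$.

Let $J$ be the homotopy pushout of $Y \leftarrow D \to \bar D$. It is the Borel construction of the homotopy pushout of $\wt Y \leftarrow \cD \to \cD/\iota$, and it is obtained from $Y$ by attaching countably many cells of dimension at most $2m+1$. Since $\wt Y$ is $(k-1)$-connected, there is a retraction $\kappa : J \to Y$ over $B$. For the same reason $\kappa|\bar D$ factors up to homotopy through the section $z$, so $\kappa^*\xi$ is trivial over $\bar D$. Fix a trivialisation. It induces an invariant orthogonal trivialisation of $V$ over the image of $t$.

\medskip
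\noindent
{\em Step 4: plumbing.} The part of $V$ over the image of $t$ is now an invariant open set $R = \cD \times \R^j \times \R^j$, in which $(x,u,w)$ is the vector $w$ over $t(x,u)$. Define a free involution of $R$, commuting with $\Gamma$, by
\[ \iota(x,u,w) := (\iota x,w,u). \]
Its graph is closed in $V \times V$. Indeed, suppose that $(x_n,u_n,w_n)$ and $(\iota x_n,w_n,u_n)$ both converge in $V$. Then the fibre coordinates $w_n$ and $u_n$ are bounded, and so are $e(x_n)$ and $e(\iota x_n)$. As $(e,e\iota)$ is proper, a subsequence converges in $R$, and so the two limits are exchanged by $\iota$.

It follows that the quotient $U_1$ of $V$ by this involution is a manifold and that $V \to U_1$ is a local diffeomorphism. The action of $\Gamma$ on $U_1$ is smooth. It is free because $\Gamma \times \Z/2$ acts freely on $\cD$.

The open set $R/\iota \subset U_1$ is a vector bundle of rank $2j$ over $\cD/\iota$, so it has property (P) by Lemma \ref{gluelem} with $U_0$ empty. Now apply Lemma \ref{gluelem} with $U_0 = R/\iota$, $W = V$ and $X_0 = \wt Y - {\rm Im}(t)$. We find that $U_1$ has property (P) and that $(U_1)_{h\Gamma} \simeq J$.

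The tangent bundle of $J$ is $\R^s \oplus \xi$ over $Y$ and is the bundle (\ref{frameeqn}) over $\bar D$. By the choices of the framing and the trivialisation in Step 3, it is stably isomorphic to $\kappa^*\xi$.

\medskip
\noindent
{\em Step 5: handles.} Let $Z$ be the mapping cylinder of $\kappa$ relative to $Y$. It is obtained from $J$ by attaching countably many cells of dimensions $1, \dots, c$, and it deformation retracts onto $Y$. Both the map to $B$ and $\kappa^*\xi$ extend over $Z$. Applying Lemma \ref{handlelem} once in each dimension, we enlarge $U_1$ to a manifold $U$ with property (P) and a smooth free action such that $U_{h\Gamma} \simeq Z$.

Hence the equivariant local diffeomorphism $V \to U$ is a homotopy equivalence. So $U \simeq K$, the action on $H_k(U) = H$ is the monodromy, and $U_{h\Gamma} \simeq E$ has stable tangent bundle $\xi$. The action preserves orientations since it does so on $V$. Moreover $U$ is simply connected at infinity.

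\medskip
\noindent
{\em Step 6: the invariants of $U$.} By Theorem \ref{classthm} it remains to show that, for one orientation of $U$, its invariants $\phi_U$ and $\alpha_U$ are $\phi$ and $\alpha$.

Represent $x, x' \in H$ by maps $f, f' : S^k \to \wt Y$ with $f \times f'$ transverse to $(e,e\iota)$. Lift them to $V$ by small generic sections $w, w'$. The resulting spheres in $U$ have two kinds of intersection. Those already present in $V$ sum to the Euler class of $\xi$ evaluated on the intersection of $x$ and $x'$ in $H_j(\wt Y)$. This group is zero.

Those created by the plumbing are the solutions $(a,a',y) \in S^k \times S^k \times \cD$ of
\[ f(a) = t(y,w'(a')), \qquad f'(a') = t(\iota y,w(a)). \]
By properness and transversality they correspond, for small $w$ and $w'$, to the intersections of $f \times f'$ with $(e,e\iota)$. In the coordinates of $R$ the two local intersection numbers are given by the same determinant, up to a sign depending only on the dimensions. The intersection number of $f \times f'$ with $(e,e\iota)$ is unchanged by the proper homotopy to $(e_0,e_0\iota)$. Up to such a sign, it is therefore the degree $\phi_{\psi_\beta}(x,x')$. By (\ref{psieqn}) we can orient $U$ so that $\phi_U = \phi$.

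For $k$ even, $\alpha_U(x)$ and $\alpha(x)$ have the same stabilisation $S\eta(x)$ and the same Euler number, so they agree.

Let $k$ be odd. By the Smale--Hirsch theorem we may take $f$ to be a generic immersion with trivial normal bundle. Its lift is an immersion in $U$ with normal bundle $\eta(x)$, for either orientation of $U$. Let it have $\mu_1$ double points in $V$ and $\mu_2$ further ones created by the plumbing. As above, $\mu_2$ is the number of $\Z/2$-orbits of intersections of $f \times f$ with $(e,e\iota)$. Since $\iota$ is free, the parity of this number is unchanged by the proper equivariant homotopy to $(e_0,e_0\iota)$. Hence $\mu_2 \equiv q_{\psi_\beta}(x) \equiv \beta(x,x)$ mod $2$.

We claim that $\mu_1$ is even. The multiple points of $f$ form a compact subset of $\wt Y$ of dimension at most $2k-s = j < k$. As $\wt Y$ is $(k-1)$-connected, $\xi$ is trivial near this subset. So $f$ has a lift to $\wt Y \times \R^j$ with exactly $\mu_1$ double points and with trivial normal bundle. But $\wt Y \times \R^j$ is open in the contractible manifold $\wt Y_B \times \R^j$, where (\ref{immeqn}) gives $\mu_1\tau = 0$. This proves the claim.

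By (\ref{immeqn}) and Lemma \ref{betalem} we conclude that $\alpha_U(x) = \eta(x) + \beta(x,x)\tau = \alpha(x)$.
\end{proof}

\section{The global derivative and $\pi_0\Homeo(M)$} \label{mcgsec}

Since $M$ is the one-point compactification of $M - *$, every action on $M - *$ extends to an action on $M$ by homeomorphisms fixing $*$.

\begin{proof}[Proof of Theorem \ref{genthm}]
With $G_0$ as in Proposition \ref{familyprop}, the subgroup $\rho^{-1}(G_0)$ has finite index in $\Gamma$, so it has a finite classifying space $B$ of dimension at most $d$. Proposition \ref{familyprop} gives a quadratic family over $B$ with monodromy $\rho$, to which we apply Proposition \ref{realprop}.
\end{proof}

For $k \equiv 3$ mod $4$ we must also realise a finite index subgroup of $\mathcal{T}(M)$. Crowley \cite[\S 3]{Cr}, following Kreck and Krylov, detects the corresponding smooth classes on $M_r^6$ and $M_r^{14}$ by a $1$-cocycle with values in $H^* := \Hom(H,\Z)$, the global derivative. Using it he embeds the mapping class group, modulo homotopy spheres, in the Jacobi group $H^* \rtimes \Aut(\phi)$. We run this idea in reverse, using $\xi$ to prescribe the cocycle.

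\begin{Lemma} \label{jacobilem}
Let $k \equiv 3$ mod $4$ and $k \geq 6d+9$. Let $\Gamma_0 \subset G_0$, and suppose that $\Gamma := H^* \rtimes \Gamma_0$ has a finite classifying space $B$ of dimension at most $d$. Then $\Gamma$ has an action on $M$, smooth and free away from a fixed point and inducing $\Gamma \to \Gamma_0$ on $H$, such that $\Gamma \to \pi_0\Homeo(M)$ is injective.
\end{Lemma}

\begin{proof}
Since $\pi_{k-1}(SO) = 0$ we may take $\eta = 0$. Choose a quadratic family over $B$ with monodromy $\Gamma \to \Gamma_0$. We shall replace its bundle $\xi$.

The Serre spectral sequence gives $H^{k+1}(E,z(B)) \cong H^1(\Gamma;H^*)$. Let $u$ be the class of the cocycle $(x,A) \mapsto x$. The space $E/z(B)$ is homotopy equivalent to a finite complex of dimension at most $k+d \leq 2k$. By Serre's theorem on cohomotopy, a non-zero multiple of $u$ is therefore induced by a map $h : E/z(B) \to S^{k+1}$. As $k+1 < 2j-2$, there is an oriented rank $j$ bundle $\xi_0$ over $S^{k+1}$ with $p_{(k+1)/4}(\xi_0) \neq 0$. The bundle $h^*\xi_0$ is trivial over the section and over the fibre, so we may take it as $\xi$. Let $\Gamma$ act as in Proposition \ref{realprop}.

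Elements outside $H^*$ act non-trivially on $H$. For $0 \neq x \in H^*$, the mapping torus of $x$ on $M - *$ is the Borel construction of the subgroup generated by $x$. Its class $p_{(k+1)/4}$ is thus a non-zero multiple of $x \in H^* = H^1(\Z;H^*)$. It is an open subset of the mapping torus of $x$ on $M$, which consequently has a non-zero rational Pontrjagin class in degree $k+1$. The manifold $M \times S^1$ has none, and rational Pontrjagin classes are topological invariants. So $x$ is not isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{actcor}]
If $b = 0$ the mapping class group is finite and there is nothing to prove. Otherwise $b \geq 2$, since $\phi$ is unimodular and either even or skew-symmetric. Put $d := \lfloor b^2/4 + 3b/2 \rfloor \geq 4$. The hypothesis $2k \geq 3(b+3)^2$ implies that $k \geq 6d+9$.

Let $G' \subset \Aut(\phi)$ be the stabiliser of the rational Pontrjagin class $p \in H^k(M;\Q)$, where $p = 0$ unless $4$ divides $k$. This is an arithmetic group which contains $\Aut(\alpha)$ and the image of $\pi_0\Homeo(M)$. The element $\alpha(x)$ is determined up to finitely many possibilities by $\phi(x,x)$ and $p(x)$, and $\alpha$ is determined by its values on a basis. So $\Aut(\alpha)$ has finite index in $G'$.

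Let $\Gamma_0$ be a torsion-free subgroup of finite index in $G_0$. It has a finite classifying space \cite{BS}. It also acts freely and properly on the symmetric space of $\Aut(\phi \otimes \R)$, whose dimension is at most $b^2/4 + b/2$. Hence both $\Gamma_0$ and $H^* \rtimes \Gamma_0$ have finite classifying spaces and cohomological dimension at most $d$. By \cite[VIII.7.1]{Br} they have finite classifying spaces of dimension at most $d$.

By Propositions \ref{familyprop} and \ref{realprop}, $\Gamma_0$ acts on $M$, inducing its given action on $H$. For $M = M_r^{2k}$ we have $G' = \Aut(\phi)$, and this proves Corollary \ref{actcor}.

If $k \not\equiv 3$ mod $4$, take $\Gamma = \Gamma_0$. It injects into $\pi_0\Homeo(M)$, and its index there is finite because $\mathcal{T}(M)$ is finite by Lemma \ref{torellilem}.

If $k \equiv 3$ mod $4$, take $\Gamma = H^* \rtimes \Gamma_0$, acting as in Lemma \ref{jacobilem}. It injects into $\pi_0\Homeo(M)$. The subgroup $H^* \cong \Z^b$ has finite index in $\mathcal{T}(M)$ by Lemma \ref{torellilem}, and $\Gamma_0$ has finite index in $G'$. So $\Gamma$ again has finite index.

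In both cases the action is the required splitting over $\Gamma$.
\end{proof}

\begin{Remark}
Every element of $\Gamma$ acts with zero topological entropy, however large its eigenvalues on $H$. Indeed, $M - *$ is the disjoint union of $R/\iota$, $V - R$ and the cocores of the handles, and $\Gamma$ acts freely and properly on each of these finitely many invariant pieces. By Poincar\'e recurrence, the only probability measure invariant under a non-trivial element is the point mass at $*$, and the variational principle applies. For a single homeomorphism this phenomenon goes back to Pugh's counterexample to the $C^0$ entropy conjecture \cite{Pu}.
\end{Remark}

\begin{thebibliography}{9999}

\bibitem[Ba]{Ba} H.~J.~Baues, {\em On the group of homotopy equivalences of a manifold}, Trans. A.M.S. {\bf 348} (1996), 4737--4773.

\bibitem[BM]{BM} M.~G.~Barratt and M.~E.~Mahowald, {\em The metastable homotopy of $O(n)$}, Bull. A.M.S. {\bf 70} (1964), 758--760.

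\bibitem[BS]{BS} A.~Borel and J.-P.~Serre, {\em Corners and arithmetic groups}, Comment. Math. Helv. {\bf 48} (1973), 436--491.

\bibitem[BLL]{BLL} W.~Browder, J.~Levine and G.~R.~Livesay, {\em Finding a boundary for an open manifold}, Amer. J. Math. {\bf 87} (1965), 1017--1028.

\bibitem[Br]{Br} K.~S.~Brown, {\em Cohomology of groups}, Springer, New York, 1982.

\bibitem[BLR]{BLR} D.~Burghelea, R.~Lashof and M.~Rothenberg, {\em Groups of automorphisms of manifolds}, with an appendix by E.~Pedersen, LNM {\bf 473}, Springer, Berlin, 1975.

\bibitem[Cr]{Cr} D.~J.~Crowley, {\em On the mapping class groups of $\#_r(S^p \times S^p)$ for $p = 3, 7$}, Math. Z. {\bf 269} (2011), 1189--1199; arXiv:0905.0423.

\bibitem[Fi]{Fi} D.~Fisher, {\em Groups acting on manifolds: around the Zimmer program}, arXiv:0809.4849.

\bibitem[Fr]{Fr} M.~Freedman, {\em Controlled Mather--Thurston theorems}, arXiv:2006.00374.

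\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, {\em Abelian quotients of mapping class groups of highly connected manifolds}, arXiv:1407.4680.

\bibitem[HQ]{HQ} A.~Hatcher and F.~Quinn, {\em Bordism invariants of intersections of submanifolds}, Trans. A.M.S. {\bf 200} (1974), 327--344.

\bibitem[KS]{KS} R.~C.~Kirby and L.~C.~Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies {\bf 88}, Princeton, 1977.

\bibitem[Kra]{Kra} M.~Krannich, {\em Mapping class groups of highly connected $(4k+2)$-manifolds}, arXiv:1902.10097.

\bibitem[KRW]{KRW} M.~Krannich and O.~Randal-Williams, {\em Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic}, arXiv:2105.11158.

\bibitem[Kre]{Kre} M.~Kreck, {\em Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, LNM {\bf 763}, 643--663, Springer, Berlin, 1979.

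\bibitem[MT]{MT} K.~Mann and B.~Tshishiku, {\em Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[Ma]{Ma} V.~Markovic, {\em Realization of the mapping class group by homeomorphisms}, Invent. Math. {\bf 168} (2007), 523--566.

\bibitem[MS]{MS} V.~Markovic and D.~\v{S}ari\'c, {\em The mapping class group cannot be realized by homeomorphisms}, arXiv:0807.0182.

\bibitem[Mo]{Mo} S.~Morita, {\em Characteristic classes of surface bundles}, Invent. Math. {\bf 90} (1987), 551--577.

\bibitem[Pu]{Pu} C.~C.~Pugh, {\em On the entropy conjecture}, Dynamical systems, Warwick 1974, LNM {\bf 468}, Springer, Berlin, 1975.

\bibitem[Si]{Si} L.~C.~Siebenmann, {\em The obstruction to finding a boundary for an open manifold of dimension greater than five}, PhD thesis, Princeton University, 1965.

\bibitem[Su]{Su} D.~Sullivan, {\em Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. {\bf 100} (1974), 1--79.

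\bibitem[T]{T} W.~Thurston, {\em Foliations and groups of diffeomorphisms}, Bull. A.M.S. {\bf 80} (1974), 304--307.

\bibitem[Wa1]{Wa1} C.~T.~C.~Wall, {\em Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. {\bf 75} (1962), 163--189.

\bibitem[Wa2]{Wa2} C.~T.~C.~Wall, {\em Classification problems in differential topology IV. Thickenings}, Topology {\bf 5} (1966), 73--94.

\end{thebibliography}
\end{document}
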